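\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CC}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\,d\mathrm{vol}}

\begin{document}
\title{Integration by parts and the KPZ exponent for a Hamiltonian spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the integrable classical Heisenberg chain at infinite temperature, the spin carried across a bond in time $t$ has variance of order exactly $t^{2/3}$. The evolution is deterministic. The proof rests on a Stein identity in which the Gaussian shift is replaced by the insertion of a soliton.
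\end{abstract}
\maketitle

\section{Background}

White noise is invariant for the slope of the Kardar--Parisi--Zhang equation
\[
\partial_t h=\tfrac12(\partial_xh)^2+\tfrac12\partial_x^2h+\xi ,
\]
and in this equilibrium $h(t,0)-h(0,0)$ has variance of order $t^{2/3}$ \cite{BQS}. This increment is the integrated current of a conserved field. One can therefore ask for the same exponent in any conservative dynamics with an invariant product measure.

Gu and Quastel \cite{GQ} derived the invariance from Stein's equation and an integration by parts. Some of the flows they survey, such as KdV and the Galerkin truncation of Burgers' equation, preserve white noise with no forcing at all. It is natural to ask whether the exponent needs the forcing. We show that it does not. As far as we know, this is the first proof of the KPZ exponent for a Hamiltonian system.

\subsection{Stochastic models \cite{CG,BCS,BS,BQS}}
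For last passage percolation, simple exclusion and KPZ itself, the order $t^{2/3}$ follows from the invariant measure and monotone couplings. Gaussian integration by parts gives the underlying variance identity \cite{GK}, and it relates covariances to polymer coalescence \cite{GQX,RSZZ}. The flow studied here has neither a monotone coupling nor a polymer representation.

\subsection{Hamiltonian flows \cite{Spohn,Doyon}}
Fluctuating hydrodynamics predicts KPZ scaling for sound waves in anharmonic chains \cite{Spohn}. Doyon \cite{Doyon} obtains lower bounds on the exponent under clustering assumptions on dynamical correlations. For integrable flows, there are proofs of invariance \cite{QV,KMV,AKV} and of ballistic motion of quasiparticles \cite{Agg}.

\subsection{Heisenberg magnets \cite{LZP,DKSD,KP}}
KPZ scaling of spin transport was found numerically in the quantum Heisenberg chain \cite{LZP}, in its integrable classical version \cite{PZ,DKSD}, and in a time discretization of the latter \cite{KP}. It has also been measured in cold atoms \cite{Wei}. Kinetic theory attributes the exponent to very large, slow solitons \cite{GV,DGIV}. The bounds we know of say that the diffusion constant of the quantum chain is positive \cite{Prosen} and, on the basis of the thermodynamic Bethe ansatz, infinite \cite{IDMP}. We prove the exponent for the two classical models.

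\subsection{Integration by parts method}
For each value $\lambda$ of the spectral parameter, the Lax pair defines a height function $\Phi(\lambda)$. Let $\Delta$ be the Laplacian of the hyperbolic $\lambda$-plane. Our main identity says that $(\Delta-2)\Phi$ is a divergence, up to an error of order one. Its covariance with an arbitrary functional $F$ is the averaged change in $F$ when one soliton is added.

This limits the fluctuations of $\Phi$ to roughly $1+|\E\Phi|^{1/2}$, while the mean is explicit and of order $t|\lambda|^{-3}$. So the transfer matrix in the time direction stays of order one down to $|\lambda|\approx t^{1/3}$, and no further. The spin current is its coefficient of $1/\lambda$. This makes the picture of \cite{GV,DGIV} rigorous.

The plan of looking for an identity valid for all $F$ comes from \cite{GQ}. Extracting moment bounds from such an identity is standard in Stein's method \cite{Chat}. The use of a square whose sides carry independent variables follows \cite{CG,BCS}. Lax pairs, B\"acklund transformations and refactorization maps are classical \cite{FT,Ves}.

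\subsection*{Organization of the paper.}
Section~\ref{s.main} states the results and the integration by parts formula, and deduces the upper bound. Sections~\ref{s.ibp} and~\ref{s.size} prove the two propositions used there. Section~\ref{s.lower} gives the lower bound, and Section~\ref{s.cont} passes to continuous time.

\section{Main results}\label{s.main}

Let $\Sp$ be the unit sphere in $\mathbb R^3$, with uniform probability measure $dU$. The Ishimori chain \cite{Ish,FT}, also called the integrable lattice Landau--Lifshitz model, is
\begin{equation}\label{e.chain}
\dot S_x=j_{x-1}-j_x,\qquad j_x=\frac{2\,S_{x+1}\times S_x}{1+S_x\cdot S_{x+1}},\qquad S_x\in\Sp,\ x\in\mathbb Z .
\end{equation}
Its Hamiltonian is a multiple of $\sum_x\log(1+S_x\cdot S_{x+1})$. An \emph{equilibrium solution} is a continuous process which satisfies \eqref{e.chain} in integrated form, and whose spins at each fixed time are independent and uniform. For such spins $\E|j_x|<\infty$, so the integrals make sense.

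\begin{theorem}\label{t.main}
An equilibrium solution exists, and two equilibrium solutions with the same initial data agree almost surely. There are absolute constants $c,C,t_0>0$ such that $J=\int_0^tj_0(r)\,dr$ satisfies
\begin{equation}\label{e.main}
c\,t^{2/3}\le\E|J|^2\le C\,t^{2/3},\qquad \Pb(|J|\ge c\,t^{1/3})\ge c,\qquad t\ge t_0 .
\end{equation}
\end{theorem}

For Gibbs measures at finite temperature, existence and uniqueness were proved in \cite{AKV}.

We work with the discretization of Krajnik and Prosen \cite{KP}. For $0<\tau\le1$, a pair of neighboring spins is updated by
\begin{equation}\label{e.map}
(S_1,S_2)\mapsto(S_1-\tau j^\tau,\ S_2+\tau j^\tau),\qquad
j^\tau=\frac{S_2\times S_1+\tau(S_1-S_2)}{\varsigma^2+\tau^2},
\end{equation}
where $\varsigma^2=\frac12(1+S_1\cdot S_2)$. One step, of duration $\tau$, updates all pairs $(2x,2x+1)$ and then all pairs $(2x-1,2x)$.

\begin{theorem}\label{t.disc}
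Start from independent uniform spins. Let $J$ be the spin carried from site $0$ to site $1$ in $n$ steps, and put $t=n\tau$. Then \eqref{e.main} holds, with constants independent of $\tau\in(0,1]$.
\end{theorem}

From now on, constants are absolute unless marked otherwise, $\|\cdot\|_r$ is the $L^r$ norm, and $s=7/4$.

On the upper half plane $\HH$, we write $d$, $\Delta$ and $d\mathrm{vol}$ for the hyperbolic distance, Laplacian and area. Throughout, $b=\im\lambda$. For $S\in\mathbb R^3$ let $\hat S=S\cdot\sigma$, where $\sigma$ is the vector of Pauli matrices. We identify $U\in\Sp$ with the line in $\CC^2$ spanned by a unit vector $u$ with $\hat Uu=u$. The projection onto this line is $P_U=(1+\hat U)/2$, and an invertible matrix $T$ acts on $\Sp$ by a conformal map $U\mapsto TU$. For $\zeta\in\HH$ define the Lax matrix
\[
L_\zeta(S;\lambda)=\lambda-\re\zeta-i\im\zeta\,\hat S=(\lambda-\zeta)P_S+(\lambda-\bar\zeta)P_{-S}.
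\]

\begin{lemma}\label{l.ref}
Let $\zeta\ne\eta$ in $\HH$. For each $(S_1,S_2)\in\Sp\times\Sp$ there is exactly one $(S_1',S_2')\in\Sp\times\Sp$ with
\[
L_\eta(S_2;\cdot)L_\zeta(S_1;\cdot)=L_\zeta(S_2';\cdot)L_\eta(S_1';\cdot).
\]
The resulting map is a measure preserving bijection. For $\zeta=i+\tau$ and $\eta=i-\tau$ it is \eqref{e.map}.
\end{lemma}

\begin{proof}
Write the equation as $(\lambda-\mathbf c)(\lambda-\mathbf a)=(\lambda-\mathbf a')(\lambda-\mathbf c')$, that is, $\mathbf a'+\mathbf c'=\mathbf a+\mathbf c$ and $\mathbf a'\mathbf c'=\mathbf{ca}$. Put $M=\im\zeta\,S_1+\im\eta\,S_2$ and
\[
Q=\mathbf a^*-\mathbf c=\re(\zeta-\eta)-i\hat M .
\]
This is a nonzero multiple of a unitary matrix. Eliminating $\mathbf c'$ and using $\mathbf a'^2=2\re\zeta\,\mathbf a'-|\zeta|^2$ gives $\mathbf a'Q=Q\mathbf a$, which proves uniqueness. Conversely, $Q$ commutes with $\mathbf a+\mathbf c$, and $Q\mathbf{ac}=\mathbf{ca}Q$. So $\mathbf a'=Q\mathbf aQ^{-1}$, $\mathbf c'=Q\mathbf cQ^{-1}$ is a solution.

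The map thus exchanges the two spins and rotates both about $M$, by an angle depending only on $|M|$. Given $M$, the law of the pair is invariant under such rotations. The inverse is the same map with $\zeta$ and $\eta$ exchanged. Conjugation by $Q=2\tau-i\hat M$ gives \eqref{e.map}.
\end{proof}

Orient the edges of $\mathbb Z^2$ down and to the right. Give vertical edges the parameter $i+\tau$ and horizontal edges the parameter $i-\tau$. Put the initial spins on a staircase, with $S_0$ on the edge from $(0,1)$ to $(0,0)$ and $S_1$ on the edge from $(0,0)$ to $(1,0)$. Each update then takes the left and bottom edges of a face to its top and right edges. We need only the square with corners
\[
A=(0,n),\qquad p=(0,0),\qquad q=(n,n),\qquad Z=(n,0).
\]
The updates of the bond $(0,1)$ are the faces on the diagonal from $p$ to $q$. Since spin is conserved,
\begin{equation}\label{e.J}
J=\sum_{\text{left side}}S-\sum_{\text{top side}}S .
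\end{equation}

Call an assignment $\omega$ of spins to the edges of the square \emph{flat} if the product of Lax matrices along a path depends only on its endpoints. Later factors go on the left, and an edge traversed backwards contributes the inverse. By Lemma~\ref{l.ref}, the flat assignments are exactly the trajectories of the dynamics. They are parametrized by the spins on any down-right path from $A$ to $Z$, and \emph{the spins on each such path are independent and uniform}.

Let $T_{vv'}(\lambda)$ be the product from the vertex $v$ to the vertex $v'$, normalized to have determinant one. Its sign plays no role, and we always take $\lambda\ne i\pm\tau$. Set
\[
D_{vv'}=\log\|T_{vv'}\|^2,\qquad g(D)=D\coth D-1,\qquad G_{vv'}=g(D_{vv'}).
\]
The function $g$ is nonnegative and $1$-Lipschitz, with $D-1\le g(D)\le D$. Our height function is
\[
\Phi(\lambda)=G_{Aq}(\lambda)-G_{Ap}(\lambda).
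\]

For $\lambda\in\HH$ and $U\in\Sp$, put $U_v=T_{Av}(\lambda)U$. We show in Section~\ref{s.ibp} that there is a flat assignment $\B_{\lambda,U}\omega$ whose transfer matrices are
\begin{equation}\label{e.gauge}
\mu\mapsto L_\lambda(U_{v'};\mu)\,T_{vv'}(\mu)\,L_\lambda(U_v;\mu)^{-1}.
\end{equation}
This is the B\"acklund transformation which adds a soliton with eigenvalue $\lambda$; the point $U$ encodes its position and phase. Finally, with gradients taken on $\Sp$ and transfer matrices evaluated at $\lambda$, let
\[
\beta_T(U)=\log|Tu|^2,\qquad w_\lambda=\nabla(\beta_{T_{Aq}}-\beta_{T_{Ap}})\cdot\nabla\beta_{T_{AZ}} .
\]

\begin{proposition}[Integration by parts for the spin chain]\label{p.ibp}
For each real $f\in C_c^\infty(\HH)$ there is a random variable $\Gamma_f$, with $\|\Gamma_f\|_s\le C\int(|f|+|\nabla f|)\dv$, such that for every bounded $F=F(\omega)$,
\begin{equation}\label{e.ibp}
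\begin{aligned}
\int_\HH(\Delta f-2f)\Cov(F,\Phi)\dv
={}&\int_\HH f\;\E\!\int_\Sp(F\circ\B_{\lambda,U}-F)\,w_\lambda(U)\,dU\dv\\
&+\Cov(F,\Gamma_f).
\end{aligned}
\end{equation}
Here $|\nabla f|$ is the hyperbolic norm of the gradient.
\end{proposition}

From it we will obtain the size of $\Phi$, in terms of
\[
m(\lambda)=1+t^{1/2}\,b\,|\lambda|^{-5/2}.
\]

\begin{proposition}\label{p.size}
\begin{enumerate}
\item[(i)] For $|\lambda|\ge2$ we have $|\E\Phi|\le Cm^2$. As $|\lambda|\to\infty$,
\[
\E\Phi=-\tfrac{32}3\,t\,b^2|\lambda|^{-6}\,(\re\lambda+O(1)).
\]
\item[(ii)] For every $\lambda$, $\|(D_{pq}-|\Phi|)_+\|_4\le C$.
\item[(iii)] There is a decomposition $\Phi-\E\Phi=X_1+X_2$, measurable in $\lambda$, with $\|X_1\|_4\le Cm(\lambda)$ and $\|X_2\|_s\le C$.
\end{enumerate}
\end{proposition}

We can now prove the upper bound in Theorem~\ref{t.disc}. The matrix $T_{pq}$ is analytic for $|\lambda|>\sqrt2$ and unitary for real $\lambda$. By \eqref{e.J},
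\begin{equation}\label{e.exp}
T_{pq}(\lambda)=1+i\hat J/\lambda+O(\lambda^{-2}),\qquad\lambda\to\infty .
\end{equation}
So $D_{pq}$ is subharmonic there and vanishes on the real axis, and $yD_{pq}(iy)\to2|J|$ as $y\to\infty$. Comparison with its harmonic majorant in $\HH\cap\{|\lambda|>R\}$ gives
\[
|J|\le\frac R\pi\int_0^\pi D_{pq}(Re^{i\theta})\sin\theta\,d\theta,\qquad R\ge2 .
\]
Let $N=tR^{-3}$, so that $m\le1+\sqrt N$ on this semicircle. By Proposition~\ref{p.size}, $|J|/R\le C(1+N)+Y_1+Y_2$ with $\|Y_1\|_4\le C(1+\sqrt N)$ and $\|Y_2\|_s\le C$. Hence
\begin{equation}\label{e.tail}
\Pb(|J|>CRy)\le Cy^{-s}\qquad\text{for }R\ge2,\quad y\ge\max(1,tR^{-3}).
\end{equation}
In particular, for all $n$,
\begin{equation}\label{e.L1}
\E|J|\le C(1+t)^{1/3}.
\end{equation}
Let $t\ge8$. Taking first $R=t^{1/3}x^{-1/2}$ and $y=x^{3/2}$, and then $R=2$, we get
\begin{align}
\Pb(|J|>Cx\,t^{1/3})&\le Cx^{-21/8},&&1\le x\le t^{2/3}/4,\label{e.tail1}\\
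\Pb(|J|>Cy)&\le Cy^{-s},&&y\ge t/4.\label{e.tail2}
\end{align}

For the far tail, let $J^x$ be the spin carried across $(x,x+1)$. By conservation, $J$ is within $4k$ of $k^{-1}\sum_{0\le x<k}J^{2x}$. At each step, the currents $j^\tau$ on even bonds are independent and centered. They are bounded in $L^s$, because $|j^\tau|\le3/\varsigma$ and $\varsigma^2$ is uniform on $[0,1]$. Independent centered real variables satisfy $\E|\sum\xi_x|^s\le2\sum\E|\xi_x|^s$ \cite{vBE}. So the average has $L^s$ norm at most $Ctk^{1/s-1}$, and
\begin{equation}\label{e.tail3}
\Pb(|J|>8k)\le Ct^sk^{1-2s}.
\end{equation}
Together, \eqref{e.tail1}--\eqref{e.tail3} give the upper bound:
\[
\E|J|^2\le Ct^{2/3}+C\int_{t/4}^\infty y\min(y^{-s},t^sy^{1-2s})\,dy\le Ct^{2/3}+Ct^{7/12}.
\]

\begin{remark}
Let $\mathsf C(x,t)=\E\,S_x(t)\cdot S_0(0)$ for the chain \eqref{e.chain}, with Fourier transform $\tilde{\mathsf C}(k,t)$. By uniqueness, the currents $J^x$ form a centered ergodic sequence. The conservation law then gives
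\[
\E|J|^2=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\re\tilde{\mathsf C}(k,t)}{1-\cos k}\,dk .
\]
The right side is the Fourier form of $\sum_x|x|\,\mathsf C(x,t)$. In this sense spin correlations spread over a distance $t^{2/3}$, which is the dynamical exponent $z=3/2$.
\end{remark}

\begin{remark}
We do not identify the scaling function or the limit law of $t^{-1/3}J$. The components of $J$ are symmetric, so their limit cannot be the Baik--Rains law of stationary KPZ. We also do not treat finite temperature or the quantum chain.
\end{remark}

\section{Integration by parts}\label{s.ibp}

We begin with some facts about a matrix $T\in SL_2(\CC)$. Write $T=K\exp(-\frac D2\hat V)$, where $K\in SU(2)$, $D=\log\|T\|^2$, and $V\in\Sp$ is the most contracted direction (arbitrary if $D=0$). For $T=T_{vv'}$ we call this direction $V_{vv'}$. Then $\beta_T(U)=\log(\cosh D-U\cdot V\sinh D)$, so
\begin{equation}\label{e.beta}
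\int\beta_T\,dU=g(D),\qquad|\nabla\beta_T(U)|\le\tan\tfrac12\angle(U,-V).
\end{equation}
For uniform $U$, the last expression is a random variable $\Xi$ with $\Pb(\Xi>y)=(1+y^2)^{-1}$. In particular $\Xi\in L^s$.

Let $u^\perp$ be the unit vector orthogonal to $u$ with $\det(u,u^\perp)=1$. The line through $u+zu^\perp$ defines a coordinate $z$ on $\Sp$, centered at $U$, in which the metric is $2|dz|/(1+|z|^2)$. Inner products are antilinear in the first slot. At $z=0$,
\begin{equation}\label{e.coord}
\partial_z\beta_T=\frac{\langle Tu,Tu^\perp\rangle}{|Tu|^2},\qquad
\nabla\beta_T\cdot\nabla\beta_{T'}=\re\big(\partial_z\beta_T\,\overline{\partial_z\beta_{T'}}\big),\qquad
\Delta_\Sp\beta_T=|Tu|^{-4}-1 .
\end{equation}
Also, $|Tu|^{-4}$ is the Jacobian of $U\mapsto TU$.

The matrix element of $\exp(-\frac{D''}2\hat V'')\exp(\frac{D'}2\hat V')$ between the lines $-V''$ and $V'$ has modulus $\frac12e^{(D'+D'')/2}|V'-V''|$. Applying this to $T_{v'v''}=T_{vv''}T_{vv'}^{-1}$ gives
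\begin{equation}\label{e.angle}
|V_{vv'}-V_{vv''}|^2\le4\exp(D_{v'v''}-D_{vv'}-D_{vv''}).
\end{equation}
For $v\in\{p,q\}$ put
\[
\cD_v=D_{Av}+D_{vZ}-D_{AZ}\ge0,\qquad\cE_v=G_{Av}+G_{vZ}-G_{AZ}.
\]
The matrices $T_{Av}$ and $T_{vZ}$ are independent, and their laws are invariant under conjugation by $SU(2)$. If either is unitary, then $\cD_v=0$. Otherwise $\frac14|V_{vA}-V_{vZ}|^2$ is uniform on $[0,1]$. So \eqref{e.angle} yields
\begin{equation}\label{e.defect}
\Pb(\cD_v>y)\le e^{-y},\qquad|\cE_v|\le\cD_v+2 .
\end{equation}

\begin{lemma}\label{l.w}
For every $\omega$ and $\lambda$,
\begin{gather*}
\int w_\lambda\,dU=2\Phi+\cE_p-\cE_q,\qquad\int|w_\lambda|\,dU\le CD_{pq},\\
\int\big(|U_p-V_{pq}|+|U_q-V_{qp}|\big)\,|w_\lambda|\,dU\le C .
\end{gather*}
\end{lemma}

\begin{proof}
We have $\beta_{T_{Av}}(U)=\beta_{T_{Zv}}(U_Z)-\beta_{T_{ZA}}(U_Z)$. By \eqref{e.beta} and \eqref{e.coord},
\[
\int\nabla\beta_{T_{Av}}\cdot\nabla\beta_{T_{AZ}}\,dU=\int\beta_{T_{Av}}(U)\,(dU-dU_Z)=G_{Av}-G_{vZ}+G_{AZ}.
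\]
This equals $2G_{Av}-\cE_v$, which gives the first claim.

Write $D=D_{pq}$, $V=V_{pq}$, $M_r=\exp(-\frac r2\hat V)T_{Ap}$ and $U^r=M_rU$. Then
\[
(\beta_{T_{Aq}}-\beta_{T_{Ap}})(U)=-\int_0^DV\cdot U^r\,dr,\qquad
\beta_{T_{AZ}}(U)=(\beta_{T_{AZ}M_r^{-1}}-\beta_{M_r^{-1}})(U^r).
\]
The measure $|\nabla\phi_1||\nabla\phi_2|\,dU$ is conformally invariant, so for each $r$ we may use $U^r$ as the variable. In that variable, $V\cdot U^r$ has gradient at most one. By \eqref{e.beta}, the gradient of $\beta_{T_{AZ}}$ is bounded in $L^{3/2}$. Hence for $h\ge0$,
\[
\int h\,|w_\lambda|\,dU\le C\int_0^D\|h\|_{L^3(dU^r)}\,dr .
\]
Taking $h=1$ gives the second claim. Next,
\[
\tan\tfrac12\angle(U_p,V)=e^{-r}\tan\tfrac12\angle(U^r,V),
\]
so $h=|U_p-V_{pq}|$ has norm at most $Ce^{-r/3}$. In the same way, $h=|U_q-V_{qp}|$ has norm at most $Ce^{-(D-r)/3}$.
\end{proof}

\subsection*{Removing a soliton.}
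Fix $\lambda$, and take $U$ uniform and independent of $\omega$. Until the last paragraph of this section, $\E$ includes the average over $U$. Put
\[
\psi_v(\mu)=T_{Av}(\mu)u^\perp,\qquad K_v=\det(\partial_\mu\psi_v,\psi_v).
\]
Let $\tilde U_v$ be the line orthogonal to $\psi_v(\lambda)$, so that $\tilde U_A=U$. On an edge from $v$ to $v'$, with spin $S$ and parameter $\eta$, Lemma~\ref{l.ref} gives $\tilde S$ and $U'$ such that
\[
L_\eta(S;\mu)L_\lambda(\tilde U_v;\mu)=L_\lambda(U';\mu)L_\eta(\tilde S;\mu).
\]
The matrix $L_\lambda(U';\lambda)$ has kernel $U'$ and range $-U'$. Comparing ranges at $\mu=\lambda$ shows that $U'=\tilde U_{v'}$. So the spins $\tilde S$ form a flat assignment $\tilde\omega$, and
\begin{equation}\label{e.gauge2}
T_{vv'}(\mu)=L_\lambda(\tilde U_{v'};\mu)\,\tilde T_{vv'}(\mu)\,L_\lambda(\tilde U_v;\mu)^{-1}.
\end{equation}
Comparing kernels shows that $\tilde U_v=\tilde T_{Av}(\lambda)U$. In other words, $\omega=\B_{\lambda,U}\tilde\omega$.

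Along a down-right path from $A$ to $v$, the map from $U$ and the spins $S$ to $\tilde U_v$ and the spins $\tilde S$ is a composition of measure preserving bijections. Hence
\begin{equation}\label{e.burke}
\text{$\tilde U_v$ and the spins $\tilde S$ on the path are independent and uniform.}
\end{equation}
Take $v=Z$. Since $U=\tilde T_{AZ}(\lambda)^{-1}\tilde U_Z$, the map $(U,\omega)\mapsto(U,\tilde\omega)$ is also a bijection. This shows that $\B_{\lambda,U}$ is defined on all flat assignments.

Let $\tilde u_v$ be a unit vector in the line $\tilde U_v$, and write
\[
\tilde T_{Av}(\lambda)u=\alpha\,\tilde u_v,\qquad\tilde T_{Av}(\lambda)u^\perp=\alpha'\tilde u_v+\alpha^{-1}\tilde u_v^\perp .
\]
By \eqref{e.gauge2},
\[
\psi_v(\mu)=\Big(P_{-\tilde U_v}+\frac{\mu-\lambda}{\mu-\bar\lambda}P_{\tilde U_v}\Big)\tilde T_{Av}(\mu)u^\perp .
\]
At $\mu=\lambda$ this gives $\psi_v=\alpha^{-1}\tilde u_v^\perp$ and $P_{\tilde U_v}\partial_\mu\psi_v=\alpha'\tilde u_v/(2ib)$. So by \eqref{e.coord},
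\begin{equation}\label{e.key}
K_v=\frac{\alpha'}{2ib\,\alpha}=\frac{\partial_z\beta_{\tilde T_{Av}}}{2ib},\qquad
\frac{|K_v|}{|\psi_v|^2}=\frac{|\alpha\alpha'|}{2b}=\frac{|\nabla\beta_{\tilde T_{vA}}(\tilde U_v)|}{2b}.
\end{equation}
Moreover $|\psi_Z|^{-4}=|\tilde T_{AZ}u|^4$, which is the Jacobian of $\tilde U_Z\mapsto U$ at fixed $\tilde\omega$. By \eqref{e.burke}, weighting by $|\psi_Z|^{-4}$ therefore gives $(U,\tilde\omega)$ the original law of $(U,\omega)$. With \eqref{e.key} we obtain the exact identity
\begin{equation}\label{e.mecke}
4b^2\,\E\Big[F\,\frac{\re\big((K_q-K_p)\overline{K_Z}\big)}{|\psi_Z|^4}\Big]=\E\big[(F\circ\B_{\lambda,U})\,w_\lambda(U)\big].
\end{equation}
It plays the role of the Mecke formula for a Poisson process. The same computation with absolute values, together with Lemma~\ref{l.w}, bounds the $L^1$ norm of the fraction by $Cb^{-2}\E D_{pq}$. This is locally integrable in $\lambda$, which justifies the use of Fubini's theorem below.

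\subsection*{Proof of Proposition~\ref{p.ibp}.}
It remains to recognize the fraction in \eqref{e.mecke} as a Laplacian, up to a small error. Now $U$ and $\omega$ are fixed, and $\partial,\bar\partial$ act on $\lambda$. For $v\in\{p,q\}$ define $\kappa_v$ by
\[
\frac{\langle\psi_Z,T_{vZ}\,\partial\psi_v\rangle}{|\psi_Z|^2}=\partial\log|\psi_v|^2+\kappa_v .
\]
For holomorphic vectors $\psi$ and $\phi$, Lagrange's identity gives
\[
\bar\partial\,\frac{\langle\psi,\phi\rangle}{|\psi|^2}=\frac{\det(\phi,\psi)\,\overline{\det(\partial\psi,\psi)}}{|\psi|^4}.
\]
Since $\det T_{vZ}=1$, it follows that
\begin{equation}\label{e.dbar}
\bar\partial\partial\log|\psi_v|^2+\bar\partial\kappa_v=K_v\overline{K_Z}\,|\psi_Z|^{-4}.
\end{equation}

To handle the points $i\pm\tau$, use the unnormalized products, which are polynomials in $\lambda$. This changes neither $\kappa_v$ nor $\bar\partial$ of the fraction defining it. It changes $\log|\psi_v|^2$ by a deterministic, locally integrable function. Almost surely the unnormalized vectors vanish nowhere on $\HH$, since a singular factor kills the incoming vector only if that vector lies in the line of its spin. So \eqref{e.dbar} holds in distributions on $\HH$, up to a deterministic term. That term drops out of covariances.

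Splitting $\partial\psi_v$ along $\psi_v$ and its orthogonal complement, and using \eqref{e.coord}, gives
\[
|\kappa_v|=\frac{|K_v|}{|\psi_v|^2}\;\big|\nabla\beta_{T_{vZ}}(-\tilde U_v)\big| .
\]
By \eqref{e.key}, \eqref{e.burke} and \eqref{e.beta}, the first factor is stochastically dominated by $\Xi/(2b)$. Given $U$ and the spins between $A$ and $v$, the second is dominated by $\Xi$, by rotation invariance. Thus $\|b\kappa_v\|_s\le C$.

Subtract \eqref{e.dbar} for $v=p$ from \eqref{e.dbar} for $v=q$, take real parts, and integrate against $4f\,d^2\lambda$, where $d^2\lambda=b^2\dv$. Then multiply by $F-\E F$ and take expectations. The average of $\log|\psi_v|^2$ over $U$ is $G_{Av}$. By \eqref{e.mecke} and the first claim of Lemma~\ref{l.w}, we arrive at \eqref{e.ibp} with
\[
\Gamma_f=\int f\,(\cE_p-\cE_q)\dv+4\re\iint\bar\partial f\,(\kappa_q-\kappa_p)\,dU\,d^2\lambda .
\]
Since $|\bar\partial f|\,d^2\lambda=\frac12b\,|\nabla f|\dv$, the bound on $\Gamma_f$ follows from \eqref{e.defect} and $\|b\kappa_v\|_s\le C$. \qed

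\section{Proof of Proposition~\ref{p.size}}\label{s.size}

\subsection*{The mean.}
For $\lambda,\mu\in\HH$ at distance $d$, let
\[
\rho(\lambda,\mu)=\log\frac{|\lambda-\bar\mu|}{|\lambda-\mu|}=\log\coth\frac d2,\qquad\gamma(\lambda,\mu)=g(\rho)=Q_1(\cosh d).
\]
Here $Q_1(y)=\sum_{k\ge1}y^{-2k}/(2k+1)$ is the Legendre function of the second kind. Legendre's equation and the logarithmic singularity at $\mu$ give
\begin{equation}\label{e.green}
(2-\Delta)\gamma(\cdot,\mu)=2\pi\delta_\mu,\qquad\gamma+|\nabla\gamma|\le Ce^{-2d}\quad\text{for }d\ge1 .
\end{equation}

The normalized matrix $L_\eta(S;\lambda)$ has $D=\rho(\lambda,\eta)$ and $V=S$. Along a side of the square, $\beta_T(U)$ is therefore a sum of $n$ terms $\log\cosh\rho+\log(1-x\tanh\rho)$, each with $x$ uniform on $[-1,1]$. Each term has mean $\gamma(\lambda,\eta)$ and bounded variance. Put $X=\Phi-\E\Phi$. Averaging over $U$, we get $\|X(\lambda)\|_2\le Cn$ for all $\lambda$, and
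\[
\E\Phi=-n\int_{-\tau}^\tau\partial_a\gamma(\lambda,i+a)\,da=n\int_{-\tau}^\tau Q_1'(y_a)\,\frac{\re\lambda-a}b\,da,\qquad y_a=\frac{|\lambda-a|^2+1}{2b}.
\]
Since $Q_1'(y)=-\frac23y^{-3}+O(y^{-5})$, the asymptotic formula in (i) follows. Also,
\[
|Q_1'(y)|\le\frac1{y(y^2-1)},\qquad y_a^2-1=\frac{|\lambda-a-i|^2|\lambda-a+i|^2}{4b^2}.
\]
Hence for all $\lambda$,
\begin{equation}\label{e.mean}
|\E\Phi|\le Cm^2\Lambda,\qquad\Lambda(\lambda)=1+\frac1{2\tau}\int_{-\tau}^\tau\frac{da}{|\lambda-i-a|}.
\end{equation}
This proves (i). Note that $\Lambda$ is the sum of a bounded function and a function in $L^{3/2}(d\mathrm{vol})$, with bounds independent of $\tau$.

\subsection*{Comparison of $D_{pq}$ and $\Phi$.}
The group $SL_2(\CC)$ acts by isometries on hyperbolic $3$-space, and $T$ moves the base point $o$ by the distance $\log\|T\|^2$. So the $D_{vv'}$ are the distances between the points $T_{Av}^{-1}o$. Hyperbolic space satisfies Gromov's four point condition \cite[Ch.~III.H]{BH}:
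\[
D_{pq}+D_{AZ}\le\max(D_{Ap}+D_{qZ},\,D_{Aq}+D_{pZ})+C .
\]
This gives $D_{pq}\le|\Phi|+\cD_p+\cD_q+C$, and (ii) follows from \eqref{e.defect}.

\subsection*{The fluctuations.}
The error $\Gamma_f$ is controlled only in $L^s$, so we use a norm which treats moderate and large values differently. For $m\ge1$, define the even convex function $\Psi_m$ by
\[
\Psi_m(0)=\Psi_m'(0)=0,\qquad\Psi_m''(x)=\min(m^{-4}x^2,|x|^{s-2}).
\]
With $x_m=m^{4/(4-s)}\ge1$ we have $\Psi_m(x)=x_m^s\Psi_1(x/x_m)$. So, uniformly in $m$,
\[
\Psi_m(x)\asymp\min(m^{-4}x^4,|x|^s),\qquad\Psi_m\le x\Psi_m'\le C\Psi_m,\qquad\Psi_m''\le\min(1,m^{-4}x^2).
\]
Let $\|Y\|_{[m]}=\inf\{a>0:\E\Psi_m(Y/a)\le1\}$. The first of these relations gives
\begin{equation}\label{e.norm}
\|Y\|_{[m]}\le C\|Y\|_s,\qquad\|Y\|_{[m]}\le C(1+m'/m)\|Y\|_{[m']}.
\end{equation}
It also shows that if $\|Y\|_{[m]}\le a$, then cutting $Y$ at the level $|Y|=ax_m$ gives
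\begin{equation}\label{e.split}
Y=Y_1+Y_2,\qquad Y_1Y_2=0,\qquad\|Y_1\|_4\le Cam,\qquad\|Y_2\|_s\le Ca .
\end{equation}
So (iii) will follow from an absolute bound on
\[
M=\sup_\lambda\|X(\lambda)\|_{[m(\lambda)]}.
\]
We already know that $M\le Cn$ is finite, and we may assume $M\ge2$.

Choose $\mu$ with $a:=\|X(\mu)\|_{[m(\mu)]}\ge M/2$. Write $m_0=m(\mu)$, $\Psi=\Psi_{m_0}$ and $\bar X=X(\mu)/a$, so that $\E\Psi(\bar X)=1$. We apply \eqref{e.ibp} to the bounded function
\[
F=\Psi'(\bar X).
\]
By convexity, $FY\le\Psi(Y)+\bar X\Psi'(\bar X)$ for any $Y$. Hence
\begin{equation}\label{e.dual}
\Cov(F,\Phi(\mu))\ge a,\qquad|\Cov(F,Y)|\le C\|Y\|_{[m_0]}.
\end{equation}

For $r\ge1$, let $f$ be $\gamma(\cdot,\mu)/2\pi$, cut off smoothly in the annulus $\mathcal A=\{r\le d(\cdot,\mu)\le r+1\}$. By \eqref{e.green}, $(2-\Delta)f-\delta_\mu$ is supported in $\mathcal A$ and bounded by $Ce^{-2r}$. Also $\int(|f|+|\nabla f|)\dv\le C$. Apply \eqref{e.ibp} to mollifications of $f$, and use the continuity of $\Cov(F,\Phi)$ at $\mu$. With \eqref{e.norm} and \eqref{e.dual}, this gives
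\begin{equation}\label{e.closing}
\frac M2\le CMe^{-2r}\int_{\mathcal A}\Big(1+\frac{m}{m_0}\Big)\dv+C+I,
\end{equation}
where
\[
I=\int f\;\E\!\int|F\circ\B_{\lambda,U}-F|\,|w_\lambda|\,dU\dv .
\]

For the first term, write $m=1+t^{1/2}\,(b|\lambda|^{-2})\,|\lambda|^{-1/2}$. The function $b|\lambda|^{-2}$ is harmonic. Its logarithm and $\log|\lambda|$ are both $1$-Lipschitz for $d$. Therefore $m(\lambda)\le e^{3d(\lambda,\mu)/2}m_0$, and the average of $m$ over the circle of radius $d$ about $\mu$ is at most $e^{d/2}m_0$. The area of $\mathcal A$ is at most $Ce^r$, so the first term is at most $CMe^{-r/2}$. We fix $r$, an absolute constant, so that this is at most $M/4$.

It remains to bound $I$. Put $\rho=\rho(\lambda,\mu)$. By \eqref{e.gauge}, $\B_{\lambda,U}$ changes each $D_{vv'}(\mu)$ by at most $2\rho$, and so it changes $\Phi(\mu)$ by at most $4\rho$. The bound on $\Psi''$ then gives
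\[
|F\circ\B_{\lambda,U}-F|\le\frac CM(\rho+\rho^3)\,H,\qquad H=\min(1,m_0^{-4}\bar X^2)+m_0^{-4}.
\]
Split $\bar X$ as in \eqref{e.split}. Then $H\le m_0^{-4}\bar X_1^2+m_0^{-2}|\bar X_2|+m_0^{-4}$. Thus
\[
H\le2,\qquad\E H\le Cm_0^{-2},\qquad\|H\|_2\le Cm_0^{-1}.
\]
On the support of $f$ we have $m\le Cm_0$. There, \eqref{e.mean} gives $|\E\Phi|\,\E H\le C\Lambda$, and \eqref{e.split} for $X(\lambda)$ gives $\E[H|X(\lambda)|]\le CM$. By Lemma~\ref{l.w} and (ii),
\[
\E\Big[H\int|w_\lambda|\,dU\Big]\le C\,\E[HD_{pq}(\lambda)]\le C(\Lambda+M).
\]
The function $f\,(\rho+\rho^3)$ is bounded in $L^1\cap L^3(d\mathrm{vol})$, so $I\le C$. Now \eqref{e.closing} gives $M\le C$. \qed

\section{The lower bound in Theorem~\ref{t.disc}}\label{s.lower}

Adding a soliton at $\lambda$ moves $J$ by an amount of order $b$. If many such solitons already cross the bond, one more hardly changes the law of $J$. So $J$ cannot be concentrated on a scale much smaller than $b$. We now make this precise.

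Let $N\ge1$ be a constant, to be chosen, and let $R=(t/N)^{1/3}$. We assume that $R$ exceeds a large absolute constant. Put
\[
\phi(x)=\min(|x|/R,1),\qquad\delta=\E\phi(J).
\]
It suffices to show that $\delta\ge c$, since $\Pb(|J|\ge\delta R/2)\ge\delta/2$.

Fix a smooth $f_0\ge0$, supported in $|\lambda+1-i|\le\frac12$, with $\int f_0\dv=1$. Let $f=f_0(\cdot/R)$. On the support of $f$, Proposition~\ref{p.size} gives
\begin{equation}\label{e.N}
b\ge R/2,\qquad\E\Phi\ge cN,\qquad\|\Phi-\E\Phi\|_1\le C\sqrt N .
\end{equation}
By \eqref{e.gauge} and \eqref{e.exp}, $J\circ\B_{\lambda,U}=J+b(U_p-U_q)$. Apply \eqref{e.ibp} to $F=\phi(J)$. Both covariance terms are $O(\sqrt N)$. By Lemma~\ref{l.w}, we may replace $U_p-U_q$ by $V_{pq}-V_{qp}$ at a cost $O(1)$. We may then replace $\int w_\lambda\,dU$ by $2\E\Phi$ at a cost $O(\sqrt N)$. Therefore
\[
\int f\;\E\Phi\;\Big(\E\phi\big(J+b(V_{pq}-V_{qp})\big)-\delta\Big)\dv\le C\sqrt N .
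\]
So the bracket is at most $CN^{-1/2}$ at some $\lambda$ in the support of $f$, which we now fix. Since $\phi$ is even and subadditive, and $b\ge R/2$,
\begin{equation}\label{e.VV}
\E|V_{pq}-V_{qp}|\le4\delta+CN^{-1/2}.
\end{equation}

Next we replace these two directions by functions of single sides of the square. We have
\[
D_{Aq}-D_{Ap}\ge\Phi-1,\qquad D_{pZ}-D_{qZ}\ge\Phi-1-\cD_q .
\]
By \eqref{e.N} and \eqref{e.defect}, both exceed $c'N$ with probability at least $1-CN^{-1/2}$. So \eqref{e.angle} gives
\[
\E|V_{qp}-V_{qA}|+\E|V_{pq}-V_{pZ}|\le CN^{-1/2}.
\]
Let $U$ be uniform and independent of $\omega$. Then $U_q=T_{Aq}U$ satisfies $|U_q-V_{qA}|\le2e^{-D_{Aq}}\Xi$, with $\Xi$ independent of $\omega$. Combining these bounds with \eqref{e.VV},
\begin{equation}\label{e.UV}
\E|U_q-V_{pZ}|\le4\delta+CN^{-1/2}.
\end{equation}

Let $\ell=\lceil R^2\rceil$, which is less than $n$. Let $Y_q$ be $\ell^{-1/2}$ times the sum of the last $\ell$ spins on the top side. Define $Y_p$ in the same way on the left side. Both have $L^2$ norm one. Since $V_{pZ}$ depends only on the bottom side,
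\begin{equation}\label{e.zero}
\E\,V_{pZ}\cdot Y_p=0 .
\end{equation}

In contrast, $U_q$ is correlated with $Y_q$. Let $S^1,\dots,S^n$ be the top spins, and let $U^k$ be the image of $U$ after $k$ edges. By rotation invariance, the conditional mean of $U^{k+1}$ given the past is $\vartheta U^k$. Here $\vartheta\ge1-CR^{-2}$, because $|U^{k+1}-U^k|\le C/R$. With $\rho=\rho(\lambda,i-\tau)\asymp R^{-1}$,
\[
\E\,U^k\cdot S^k=\frac12\int_{-1}^1\frac{x-\tanh\rho}{1-x\tanh\rho}\,dx=-\tfrac23\rho+O(\rho^2).
\]
Also $\E\,U^n\cdot S^k=\vartheta^{n-k}\,\E\,U^k\cdot S^k$. Summing over the last $\ell$ edges gives $\E\,U_q\cdot Y_q\le-c_0$, with $c_0>0$ absolute. With \eqref{e.zero}, this yields
\begin{equation}\label{e.c0}
c_0\le\E|Y_q-Y_p|+\|U_q-V_{pZ}\|_2 .
\end{equation}

Finally, $\sqrt\ell\,(Y_p-Y_q)=J-J'$, where $J'$ is the quantity \eqref{e.J} for the square of side $n-\ell$ with corner $A$. This has the law of the current over $n-\ell$ steps. By stationarity and \eqref{e.L1} for the remaining $\ell$ steps, $\E\phi(J')\le\delta+CR^{-1/3}$. Hence
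\[
\E\min(|Y_q-Y_p|,1)\le2\delta+CR^{-1/3}.
\]
Since $\|Y_q-Y_p\|_2\le2$, the Cauchy--Schwarz inequality, \eqref{e.UV} and \eqref{e.c0} give
\[
c_0\le C\big(\delta+N^{-1/2}+R^{-1/3}\big)^{1/2}.
\]
Choosing $N$ large, and then $t_0$ large, we obtain $\delta\ge c$. This completes the proof of Theorem~\ref{t.disc}. \qed

\section{Continuous time: Proof of Theorem~\ref{t.main}}\label{s.cont}

\subsection*{Existence.}
Interpolate the spins and the currents $J^x$ of the discrete dynamics linearly between updates. Since $|j^\tau|\le3/\varsigma$, their time derivatives are bounded in $L^s$, uniformly in $\tau$. The processes are therefore tight for locally uniform convergence of each coordinate. In any limit as $\tau\to0$, the spins at a fixed time are independent and uniform, and $S_x(t)-S_x(0)=J^{x-1}(t)-J^x(t)$.

As functions of two uniform spins, $j^\tau\to j$ in $L^1$. Replace $j^\tau$ and $j$ by a continuous function within $\varepsilon$ of $j$ in $L^1$. By stationarity, the error in the integrated current is at most $t\varepsilon+o(1)$ in $L^1$, both before and after the limit. So $J^x(t)=\int_0^tj_x$ in the limit, which is thus an equilibrium solution.

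For given $t$, take $\tau=t/n$. The bounds of Theorem~\ref{t.disc} pass to the limit by the portmanteau theorem. Uniqueness, proved next, implies uniqueness in law, since any two solutions can be coupled through their initial data. So \eqref{e.main} holds for every equilibrium solution.

\subsection*{Uniqueness.}
Let $L_x=\lambda-i\hat S_x$ and $C_x=2+i\hat j_x$. Conjugation by $C_x$ rotates $S_x$ into $S_{x+1}$, so we may define
\[
\mathsf V_x=C_xL_x^{-1}=L_{x+1}^{-1}C_x,\qquad\operatorname{tr}\mathsf V_x=\frac{4\lambda}{\lambda^2+1}.
\]
Equation \eqref{e.chain} reads $\dot L_x=C_x-C_{x-1}=\mathsf V_xL_x-L_x\mathsf V_{x-1}$. Let $W_x$ solve $\dot W_x=\mathsf V_xW_x$ with $W_x(0)=1$. Then
\begin{equation}\label{e.lax}
L_x(t)=W_x(t)L_x(0)W_{x-1}(t)^{-1}.
\end{equation}
Suppose a second solution with the same initial data gives $W_x'$. Fix $t$ and set $Y=W_0'(t)W_0(t)^{-1}$. This matrix is analytic off $\pm i$, has determinant one, and equals $1$ at $\infty$. We show that its singularities are removable.

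Fix $\lambda\in\HH\setminus\{i\}$. At each time, the normalized $L_x$ are independent and identically distributed, with Lyapunov exponents $\pm\frac12\gamma(\lambda,i)\ne0$. By Oseledets' theorem, there is almost surely a unique line at the bond $(x,x+1)$ which decays exponentially when transported to the right. There is likewise a unique line which decays when transported to the left. Let $\psi_x^+$ and $\psi_x^-$ be unit vectors spanning them. These lines depend on $(S_y)_{y>x}$ and $(S_y)_{y\le x}$ respectively, so they are independent and uniform.

The variables $\int_0^t|j_x|$ are bounded in $L^s$. By the Borel--Cantelli lemma, $\log\|W_x\|=o(|x|)$. So \eqref{e.lax} shows that for each $r\le t$, almost surely, $W_0(r)\psi_0^\pm(0)$ is parallel to $\psi_0^\pm(r)$. Consequently
\[
\log|W_0(t)\psi_0^\pm(0)|=\int_0^t\re\langle\psi_0^\pm,\mathsf V_0\psi_0^\pm\rangle(r)\,dr .
\]
Now $\psi_0^-$ is parallel to $L_0\psi_{-1}^-$, and $\psi_0^+$ is parallel to $L_1^{-1}\psi_1^+$. The adjugate of $\mathsf V_0$ is $\operatorname{tr}\mathsf V_0-\mathsf V_0=C_0^*L_1/(\lambda^2+1)$. Since $|\lambda+i|\ge1$, we get
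\[
|\mathsf V_0\psi_0^-|\le\frac{\|C_0\|}{|P_{-S_0}\psi_{-1}^-|},\qquad
|(\mathsf V_0-\operatorname{tr}\mathsf V_0)\psi_0^+|\le\frac{\|C_0\|}{|P_{S_1}\psi_1^+|}.
\]
Each right side has the law of $2(\xi_1\xi_2)^{-1/2}$, with $\xi_1,\xi_2$ independent and uniform on $[0,1]$. Its mean is finite and independent of $\lambda$. The trace is the same for both solutions, so $\log|Y\psi_0^\pm(t)|$ has $L^1$ norm at most $Ct$. Since $|\det(\psi_0^-(t),\psi_0^+(t))|^2$ is uniform on $[0,1]$,
\[
\E\log\|Y(\lambda)\|\le C(1+t)\qquad\text{for all }\lambda\in\HH\setminus\{i\}.
\]

The function $\log\|Y\|$ is nonnegative and subharmonic. By Fatou's lemma, almost surely its means over circles about $i$ stay bounded along a sequence of radii tending to zero. These means are convex in the logarithm of the radius, so they are bounded for all small radii. The sub-mean value inequality on the disc of radius $|\lambda-i|/2$ about $\lambda$ then shows that $Y$ is bounded near $i$.

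The same holds at $-i$, because $Y(\bar\lambda)=\sigma_2\overline{Y(\lambda)}\sigma_2$, a symmetry inherited from $L_x$ and $C_x$. By Liouville's theorem, $Y=1$. The argument applies to every bond, so $W_x(t)=W_x'(t)$ for all $x$. By \eqref{e.lax}, the two solutions agree almost surely at time $t$, and by continuity they agree at all times. \qed

\end{document}
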